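\documentclass[12pt]{article}
\usepackage{times,amsfonts,amsmath,amsthm,fullpage,hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\title{Spanners with Additive Stretch $O(k)$ Need\\ Multiplicative Stretch $\Omega(\log k)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an unweighted undirected graph on $n$ vertices. An {\em $(\alpha,\beta)$-spanner} of $G$ is a subgraph in which every distance $d$ grows to at most $\alpha d+\beta$. For spanners with about $n^{1+1/k}$ edges, graphs of high girth force $\alpha+\beta=\Omega(k)$. Ben-Levy and Parter \cite{BP20} set the goal of achieving $\alpha=O(1)$ and $\beta=O(k)$, which would be optimal at all distances simultaneously. Chechik and Lifshitz \cite{CL26} recently achieved $\alpha=O(\log k)$ and $\beta=O(k)$, and stated the existence of $(O(1),O(k))$-spanners as a conjecture.

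We disprove this conjecture. For all large $k$ and all $1\le\alpha\le\log k$, there are graphs whose $(\alpha,\beta)$-spanners of size $O_k(n^{1+1/k})$ must have $\beta=\Omega\big(k\sqrt{(\log k)/\alpha}\big)$. Thus the best multiplicative stretch that is compatible with additive stretch $O(k)$ is $\Theta(\log k)$. The bound is unconditional, and it extends to emulators and to arbitrary data structures. The same graphs rule out $(O(1),O(k))$-hopsets, which answers a question from \cite{BP20,NS22}.

For constant $\alpha$ we strengthen the lower bound to $\beta\ge k^{1+\Omega(1/(\alpha(\log\log k)^2))}$, for both spanners and hopsets. We also improve the upper bound from $k^{1+O(1/\log\alpha)}$ to $k^{1+O(1/\alpha)}$.
\end{abstract}

\section{Introduction}

This paper is about the distance at which a sparse subgraph can begin to provide constant stretch. A subgraph $H$ of an unweighted undirected $n$-vertex graph $G=(V,E)$ is an {\em $(\alpha,\beta)$-spanner} if all $x,y\in V$ satisfy
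\begin{equation}\label{eq:spanner}
d_G(x,y)\le d_H(x,y)\le\alpha\cdot d_G(x,y)+\beta~.
\end{equation}
A weighted graph on $V$ that satisfies (\ref{eq:spanner}), and need not be a subgraph, is an {\em $(\alpha,\beta)$-emulator}. An {\em $(\alpha,\beta)$-hopset} of a possibly weighted graph $G$ is a set $H$ of vertex pairs, each weighted by its distance in $G$, such that any $x,y$ are joined in $G\cup H$ by a path with at most $\beta$ edges and length at most $\alpha\cdot d_G(x,y)$.

We allow size $O_k(n^{1+1/k})$, where the constant may depend on $k$, and ask how $\beta$ must grow with $k$. Logarithms are in base 2. We discuss spanners and emulators first, and hopsets afterwards.

\subsection{Spanners and Emulators}

Alth\"ofer et al.\ \cite{ADDJS93} constructed $(2k-1,0)$-spanners of this size, and Baswana et al.\ \cite{BKMP10} constructed $(k,k-1)$-spanners. Dense graphs of high girth show that $\alpha+\beta=\Omega(k)$ is necessary. For distant pairs, Elkin and Peleg \cite{EP04} obtained $\alpha=1+\eps$ with $\beta=O((\log k)/\eps)^{\log k}$; see also \cite{TZ06}. Abboud, Bodwin and Pettie \cite{ABP18} proved a nearly matching lower bound for very small $\eps$. Their bound gives no information when $\alpha$ is large.

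Constant stretch with $\beta$ polynomial in $k$ goes back to Pettie \cite{P09}. Elkin, Gitlitz and Neiman \cite{EGN19}, and independently Ben-Levy and Parter \cite{BP20}, achieved this with $\alpha=3+\eps$. For a large constant $\alpha$ one can have $\beta=k^{1+O(1/\log\alpha)}$, and for $\alpha=k^\eps$ one can have $\beta=O_\eps(k)$ \cite{BP20,NS22}. Ben-Levy and Parter called $(O(1),O(k))$-spanners the ``holy grail'' of this line of work, since they would match the girth bound at every distance. The closest result is that of Chechik and Lifshitz \cite{CL26}, who constructed $(O(\log k),O(k))$-spanners with $O(n^{1+1/k}+kn)$ edges. They list the stretch function $2k+O(d)$ as the conjectured answer.

We show that the logarithm in \cite{CL26} is necessary. For $1\le\alpha\le\log k$, spanners and emulators of size $O_k(n^{1+1/k})$ require
\[
\beta=\Omega\Big(k\sqrt{(\log k)/\alpha}\Big)
\]
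in the worst case (Theorem \ref{thm:main}). So $\beta=O(k)$ forces $\alpha=\Omega(\log k)$. To our knowledge, no lower bound beyond $\beta=\Omega(k)$ was known for a large constant $\alpha$.

For smaller $\alpha$ we obtain more. If $28\le\alpha\le c\log k/(\log\log k)^3$, for a suitable constant $c>0$, then the best possible $\beta$ satisfies
\begin{equation}\label{eq:both}
k^{1+\Omega\left(\frac{1}{\alpha(\log\log k)^2}\right)}\le\beta\le k^{1+O\left(\frac1\alpha\right)}
\end{equation}
(Theorems \ref{thm:const} and \ref{thm:upper}). We leave open the gap of $(\log\log k)^2$ in the exponent. In all our lower bounds $k$ is fixed and $n$ tends to infinity.

\subsection{Hopsets}

Hopsets were introduced by Cohen \cite{C00}, and the known tradeoffs for them resemble those for spanners. For a large constant $\alpha$ the best hopbound was $k^{1+O(1/\log\alpha)}$ \cite{BP20,NS22}. Neiman and Shabat \cite{NS22} proved that $\alpha\beta=\Omega(k)$. They also showed that their framework, which contains the earlier constructions, cannot produce $(O(1),O(k))$-hopsets. Whether such hopsets exist remained open.

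We prove that they do not exist, even for unweighted graphs. For $\alpha\le\log k$ we obtain $\alpha\beta=\Omega\big(k\sqrt{(\log k)/\alpha}\big)$. Both bounds in (\ref{eq:both}) also hold for the hopbound, where the size in the upper bound carries a logarithm of the aspect ratio.

\subsection{Technical Overview}

Our upper bound uses the stretch analysis of Elkin, Gitlitz and Neiman \cite{EGN19} for $\alpha=3+\eps$. It advances along a shortest path in jumps. Each jump passes through two pivots of the same level, and the level is chosen afresh for every jump, so that the progress pays for the detour. When no jump is available at some level, a pivot of the next level must be nearby.

In Section \ref{sec:upper} we apply this idea to the pruned hierarchy of \cite{CL26}. The logarithm of the size of a ball doubles from one level to the next, and we find that the radius needs to grow by a factor of only $2+O(1/\alpha)$. This gives the upper bound in (\ref{eq:both}).

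This upper bound also limits what a hard graph can look like. To block all the jumps, the logarithm of the size of a ball of radius $r$ should grow at least like $r^{1-O(1/\alpha)}$. To force $\beta\gg k$ it should grow more slowly than $r$, or else balls of radius $O(k)$ would exhaust the graph. So the growth rate has to drop slightly at each of many scales. This calls for many cycles at every scale, none of which runs along a hard path for a $1/\alpha$ fraction of its length.

We obtain such a graph from a reversible machine. The vertices are states of the machine, and the graph is the union of a sparse random sample of its runs, which we call routes. The machine is a tree in which every node drives its children, in directions that are determined by bits stored at the node. Along one route every node keeps its direction. The route therefore overwrites many different bits, and its end is hard to predict from its start. A walk that often changes routes randomizes the directions, so the nodes tend to move back and forth and to overwrite the same bits repeatedly.

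This gives two alternatives at every level of the tree. Walks that move the nodes of that level far are rare. Walks that do not move them far have few possible endpoints, so many of these walks collide. In both cases the number of vertices reached goes down. The savings multiply over $\Theta(\log k)$ levels. In the end, a ball of radius much larger than $k$ is still too small to contain the end of a typical route, unless that route itself is used.

\subsection{Organization}

Section \ref{sec:const} defines the machine and the random graph. Section \ref{sec:growth} bounds the sizes of balls. Section \ref{sec:rigid} deduces that almost all routes have no short detours, and Section \ref{sec:lower} derives the lower bounds. The upper bound is in Section \ref{sec:upper}, which can be read independently.

\subsubsection{Bibliographical note}

Layered graphs with many critical paths are a standard source of lower bounds \cite{W06,AB17,ABP18}. The passage from such paths to emulators, hopsets and data structures (Lemma \ref{lem:reduction}) follows \cite{AB17,ABP18,NS22}. Our machine is inspired by lamplighter groups and iterated wreath products, where the entropy of a random walk is governed by the range of the lamplighter \cite{KV83,E03}. Replacing a minimum by a weighted geometric mean, as in Lemma \ref{lem:trunc}, is familiar from Gallager's random coding bound \cite{G65}. The hierarchy in Section \ref{sec:upper} is that of \cite{CL26}, with different radii.

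\section{Construction}\label{sec:const}

The construction has positive integer parameters $h\ge1000$, $J\ge2$, $m$, $f$ and $b$. We use it in two forms, which we analyze together:
\[
\mbox{{\em Type I:}}\quad m=f=1~;\qquad\qquad\mbox{{\em Type II:}}\quad f=m+1,\quad b=1~.
\]
Put
\[
L=4hf,\qquad\theta=m/f,\qquad d=L^J,\qquad N_j=(\theta L)^j,\qquad T_j=L^{j+1}/2,
\]
\[
\kappa=1+\lceil3\log(h+1)\rceil,\qquad s=\kappa/m,\qquad\eps=10\kappa m/h~.
\]
We always assume that $\eps\le1/2$. A further integer $M$ tends to infinity while all the other parameters stay fixed.

\paragraph{The machine.}
The machine consists of $M$ complete $4hm$-ary trees with levels $0,\ldots,J$, where the roots have level 0. Each tree has $N_j$ nodes of level $j$. A {\em bit} is a variable with values in $\{\pm1\}$. A leaf stores $b$ bits. An internal node stores $2h$ bits, called {\em registers} and indexed by $\Z_{2h}$, and the position of a {\em head} on a cycle with $L$ edges. The level of a bit is the level of its node.

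The cycle is divided into $4h$ consecutive {\em blocks} of $f$ edges each, indexed by $\Z_{4h}$. The first $m$ edges of every block are {\em child edges}, and the child edges are in bijection with the children of the node. The last edge of every block is a {\em write edge}. Thus in type I every edge has both roles, and in type II every edge has exactly one. The child edges of block $i$ {\em read} register $i\bmod 2h$, and its write edge {\em writes} register $(i+h)\bmod 2h$.

We will use two properties of this layout.
\begin{itemize}
\item[(P1)] An arc of at most $h$ edges never contains both an edge that reads a register and an edge that writes the same register.
\item[(P2)] Every register has two write edges, and they are antipodal. Deleting them leaves two arcs, each containing exactly one of the two blocks that read this register.
\end{itemize}

A node performs a {\em step} $\sigma\in\{\pm1\}$ as follows. A leaf overwrites all its bits. An internal node moves its head across one edge, in direction $\sigma$. If this is a child edge, and the register it reads has value $a$, then the corresponding child performs the step $\sigma a$. If it is a write edge, then the register it writes is overwritten. Including the recursion, a step of a level-$j$ node overwrites exactly $e_j$ bits, where
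\[
e_j=b+J-j\quad\mbox{in type I},\qquad\qquad e_j=1\quad\mbox{in type II}.
\]

We will use two rules for the values that are written. Under the {\em fresh} rule they are independent and uniform.

A {\em word} is a sequence of steps. Its {\em shape} is the triple consisting of the minimum, the maximum and the last of its partial sums, where the empty sum is included. Its {\em width} is the maximum minus the minimum.

\begin{lemma}\label{lem:sweep}
Suppose that a node of level $j$ performs a word of width $r$, $1\le r\le h$, under the fresh rule. Then the final state of its subtree is uniform on a set of at most $2^{re_j}$ states. This set depends only on the initial state of the subtree and on the shape of the word.
\end{lemma}
\begin{proof}
We use downward induction on $j$. The claim is clear for a leaf. The head of an internal node crosses exactly the edges of an arc of length $r$. This arc and the final position of the head are determined by the shape and the initial state. The registers written on the arc end up independent and uniform.

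By (P1), the registers read on the arc never change. Each edge of the arc is crossed in alternating directions. Hence the child of such an edge performs a word of width 1, whose shape is determined by the given shape and the initial state. Now apply the induction hypothesis to these children, which evolve independently. In both types each edge of the arc contributes a factor of at most $2^{e_j}$ to the number of final states.
\end{proof}

\paragraph{Routes.}
Let $X$ be the set of states of the whole machine. For $x\in X$, let $x^{<j}$ be its restriction to the levels smaller than $j$. An internal node has $L2^{2h}\le2^{3h}$ states, and each tree has at most $N_j/(3h)$ nodes of level smaller than $j$. Therefore
\begin{equation}\label{eq:states}
|\{x^{<j}:x\in X\}|\le2^{MN_j}\qquad\mbox{and}\qquad|X|\le2^{2bMN_J}~.
\end{equation}

A {\em mask} $z$ assigns a sign to every bit of the machine. Let $Z$ be the set of masks. Under our second rule, a bit is overwritten by multiplying it by its sign in $z$. Let $F_z:X\to X$ be the map in which every root performs the step $+1$ under this rule. The step $-1$ then crosses the same edges backwards and multiplies the same bits again, so it inverts $F_z$.

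A {\em route} is a pair $(x_0,z)\in X\times Z$. We view it as the path $(0,x_0),(1,x_1),\ldots,(d,x_d)$, where $x_{t+1}=F_z(x_t)$.

\begin{lemma}\label{lem:period}
Along any route, a node of level $j$ performs exactly one step in every $L^j$ consecutive time steps. For $j<J$, no bit of level at least $j$ is overwritten twice within $T_j$ consecutive time steps.
\end{lemma}
\begin{proof}
Extend the route to all $t\in\Z$. We show by induction that a node of level $j$ steps with period $L^j$, and always in the same direction. This holds for the roots. If it holds for an internal node, then its head crosses each edge with period $L^{j+1}$. Between two such crossings every register is multiplied by its sign exactly twice. So a given child edge always reads the same value, and the claim passes to the child.

By (P2), a register of level $i$ is overwritten with period $T_i$. A leaf is overwritten with period $L^J\ge T_{J-1}$. The second assertion follows.
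\end{proof}

The next lemma says that a random route is hard to predict, at every scale.

\begin{lemma}\label{lem:entropy}
Fix $0\le j\le J$ and $0\le t<t'\le d$ with $g=t'-t\le L^j$. For a uniformly random route there is an event $\mathcal{E}$ of probability $1-o(1)$ such that, for all $x,y\in X$,
\[
\Pr[x_t=x,\ x_{t'}=y,\ \mathcal{E}]\le 2^{-M\theta^je_jg/2}/|X|~.
\]
\end{lemma}
\begin{proof}
Each $F_z$ is a bijection, so at any fixed time the state is uniform and independent of $z$. In particular, the step of a root reaches level $j$ with probability $\theta^j$. Let $W$ be the number of bits of level at least $j$ that are overwritten between times $t$ and $t'$. By Lemma \ref{lem:period} none of them is overwritten twice, so $\E[W]=M\theta^je_jg$. The $M$ trees make independent bounded contributions to $W$. By Chebyshev's inequality, the event $\mathcal{E}=\{W\ge\E[W]/2\}$ has probability $1-o(1)$.

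Condition on $x_t=x$ and on the signs of $z$ at the levels smaller than $j$. If $x_{t'}=y$, then whenever a bit of level at least $j$ is overwritten, it must receive its value in $y$. This determines the whole trajectory, one step after another. It thus determines $W$, and also the signs in $z$ of $W$ specific bits. The bound follows.
\end{proof}

\paragraph{The random graph.}
Let $0<\lambda_0\le e_1$ be a parameter, and put $\Delta=2^{M\lambda_0/2}\le|Z|$. Sample every route independently with probability $\Delta/|Z|$. Let $\Gamma$ be the union of the sampled routes, on the vertex set $\{0,\ldots,d\}\times X$. The first coordinate of a vertex is its {\em layer}. In expectation, $\Delta$ sampled routes pass through each vertex.

\section{The Growth of Balls}\label{sec:growth}

Define
\[
\mu=\theta\Big(s-\frac{1-\eps}{m}\Big),\qquad\tau_j=\frac{s-\mu}{e_j+s},\qquad\lambda_j=(1-\tau_j)\lambda_{j-1}\qquad(1\le j<J).
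\]
Note that $0\le\mu\le s$. Explicitly,
\begin{equation}\label{eq:tau}
\tau_j=\frac{1-\eps}{e_j+\kappa}\quad\mbox{in type I},\qquad\qquad\tau_j=\frac1f\Big(1-\frac{\eps}{1+s}\Big)\quad\mbox{in type II}.
\end{equation}
In both types $0<\tau_j\le1/2$ and $\tau_j\kappa\le s$. Throughout this section we assume that
\begin{equation}\label{eq:c1}
\lambda_j\ge60s\theta^j\qquad\mbox{for all }0\le j<J~.
\end{equation}
Our goal is to show that, beyond radius $L^j$, balls in $\Gamma$ grow at a rate of about $2^{M\lambda_j}$ per step at most.

\subsection{Programs and Covers}

A {\em sweep} is a shape whose width is between 1 and $h$. A node performs a sweep by performing any word of that shape under the fresh rule. By Lemma \ref{lem:sweep}, the choice of the word does not matter.

Let $0\le j<J$. A {\em $j$-program} $\pi$ specifies a state for the levels smaller than $j$, and a finite, possibly empty, list of sweeps for each node of level $j$. To run it, we put the levels smaller than $j$ in the specified state, and let each level-$j$ node perform its list. Let $Q_\pi(x,y)$ be the probability that this takes $x$ to $y$. Let $\#\pi$ be the total number of sweeps in $\pi$, and let $\|\pi\|$ be their total width. By Lemma \ref{lem:sweep},
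\begin{equation}\label{eq:atom}
Q_\pi(x,y)>0\quad\Longrightarrow\quad Q_\pi(x,y)\ge2^{-e_j\|\pi\|}~.
\end{equation}

Let $K$ be a nonnegative matrix indexed by $X\times X$. A {\em $j$-cover} of $K$ assigns to every state $\xi$ of the levels smaller than $j$ a finitely supported nonnegative function $c_\xi$ on $j$-programs, such that
\[
K(x,y)\le\sum_\pi c_{x^{<j}}(\pi)\,Q_\pi(x,y)\qquad\mbox{for all }x,y\in X~.
\]
It is important that the weights depend on $x$ only through $x^{<j}$. We charge programs at two rates,
\[
\phi(\pi)=\mu\|\pi\|+s\cdot\#\pi\qquad\mbox{and}\qquad\psi(\pi)=s\|\pi\|+4s\cdot\#\pi~.
\]
Let $\Phi_j(K)$ be the infimum, over all $j$-covers of $K$, of $\max_\xi\log\sum_\pi c_\xi(\pi)2^{\phi(\pi)}$. Define $\Psi_j(K)$ in the same way, with $\psi$ in place of $\phi$. Every row of $K$ has sum at most $2^{\Phi_j(K)}$. For the identity matrix both quantities are at most 0.

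If $K\le K_1K_2$ entrywise, then
\begin{equation}\label{eq:subadd}
\Phi_j(K)\le\Phi_j(K_1)+\Phi_j(K_2)\qquad\mbox{and}\qquad\Psi_j(K)\le\Psi_j(K_1)+\Psi_j(K_2)~.
\end{equation}
To see this, note that $Q_{\pi_1}Q_{\pi_2}=Q_\pi$, where $\pi$ concatenates the lists and specifies the same state as $\pi_2$. Both charges are additive under this operation. Given covers $c^1,c^2$ of $K_1,K_2$, let the pair $(\pi_1,\pi_2)$ contribute $c^1_\xi(\pi_1)c^2_{\xi_1}(\pi_2)$ to the weight of $\pi$, where $\xi_1$ is the state specified by $\pi_1$. The result is a cover of $K$.

The next two lemmas correspond to the two alternatives of the overview. The first says that children rarely move as much as their parents. This lets us raise the charge from $\phi$ to $\psi$ when we go down one level.

\begin{lemma}\label{lem:descent}
For $0\le j\le J-2$ we have $\Psi_{j+1}(K)\le\Phi_j(K)+9sMN_{j+1}$.
\end{lemma}
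\begin{proof}
Fix a $j$-program $\pi$ and an initial state $x$. We construct a random $(j+1)$-program $\pi'$, whose distribution depends only on $\pi$ and $x^{<j+1}$, such that
\begin{equation}\label{eq:goal}
Q_\pi(x,\cdot)=\E[Q_{\pi'}(x,\cdot)]\qquad\mbox{and}\qquad\log\E\big[2^{\psi(\pi')}\big]\le\phi(\pi)+9sMN_{j+1}~.
\end{equation}
Substituting (\ref{eq:goal}) into a $j$-cover proves the lemma.

Choose a word for each sweep of $\pi$. The motion of all heads of level $j$ is now fixed. Reveal the fresh values that are written to the registers of level $j$. They determine the final state of the levels up to $j$, and this is the state that $\pi'$ specifies. They also determine the word performed by each node of level $j+1$. It remains to cut these words into sweeps.

Consider a block of a level-$j$ node, and the register that it reads. The steps that write this register cut the word of the node into {\em epochs}. A {\em visit} to the block is an epoch in which one of its child edges is crossed. During an epoch the register is constant, and the head stays on one of the two arcs of (P2). So during a visit each child of the block steps in alternating directions.

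In an epoch other than the first and the last, the head starts and finishes at endpoints of its arc. Call a visit of this kind a {\em traversal} if these two endpoints differ. If they coincide, then every child of the block has net displacement 0. In a traversal all $m$ children have the same net displacement, which is the direction of the traversal times the value most recently written to the register. By (P2), each written value is used by at most one traversal. Hence the displacements of all traversals, over all blocks and all level-$j$ nodes, are independent uniform signs.

Group the visits to each block into consecutive {\em batches} of $h$ visits, the last batch possibly being smaller. Within a batch, the word of a child has width at most $h$. If this word is nonempty, we append its shape to the list of that child in $\pi'$. Lemma \ref{lem:sweep} now gives the first part of (\ref{eq:goal}). Note that the visits, traversals and batches do not depend on the revealed values.

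Consider a batch with $\nu\le h$ traversals. Let $S_0=0,S_1,\ldots,S_\nu$ be the partial sums of their displacements, and let $D=\max_{i,i'}(S_i-S_{i'})$. The first and last epochs displace a child by at most 1 each, and during a visit a child stays within distance 1 of where it began the visit. So each of the at most $m$ sweeps of the batch has width at most $D+4$. The batch therefore contributes at most $m(s(D+4)+4s)=\kappa D+8\kappa$ to $\psi(\pi')$. Moreover,
\[
\E\big[2^{\kappa D}\big]\le\sum_{i,i'}\E\big[2^{\kappa(S_i-S_{i'})}\big]\le(h+1)^2\Big(\frac{2^\kappa+2^{-\kappa}}2\Big)^\nu\le2^{\kappa+\nu(\kappa-1+1/h)}~.
\]

Let $Y$ be the number of pairs consisting of a sweep of $\pi$ and a child edge that it crosses. An arc of $r$ edges contains at most $\theta r+1$ child edges, so $Y\le\theta\|\pi\|+\#\pi$. By (P1), a sweep that crosses a child edge of a block lies inside a single visit to that block. Thus every pair belongs to exactly one visit. Every visit has at least one pair, and every traversal has at least $m$. There are $MN_{j+1}/m$ blocks at level $j$. Hence there are at most $Y/m$ traversals and at most $Y/h+MN_{j+1}/m$ batches.

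The variables $D$ of different batches are independent, so
\begin{align*}
\log\E\big[2^{\psi(\pi')}\big]&\le9\kappa\Big(\frac Yh+\frac{MN_{j+1}}m\Big)+\frac Ym\Big(\kappa-1+\frac1h\Big)\\
&\le Y\Big(s-\frac{1-\eps}m\Big)+9sMN_{j+1}\le\phi(\pi)+9sMN_{j+1}~.\qedhere
\end{align*}
\end{proof}

The second lemma accounts for collisions. A program of small width has few outcomes, so it never needs a large weight. This turns the higher charge into a saving in the exponent.

\begin{lemma}\label{lem:trunc}
If all entries of $K$ are at most 1, then for $1\le j<J$,
\[
\Phi_j(K)\le(1-\tau_j)\Psi_j(K)+2sMN_j~.
\]
\end{lemma}
\begin{proof}
Write $\tau=\tau_j$. Given a $j$-cover $c$, put $c'_\xi(\pi)=\min\{c_\xi(\pi),2^{e_j\|\pi\|}\}$. This is again a cover. Indeed, if the weight of some $\pi$ with $Q_\pi(x,y)>0$ was reduced, then by (\ref{eq:atom}) its term alone is at least $1\ge K(x,y)$. Otherwise the sum for $(x,y)$ is unchanged.

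We have $c'_\xi(\pi)\le c_\xi(\pi)^{1-\tau}2^{\tau e_j\|\pi\|}$. The definition of $\tau$ gives $\tau e_j+\mu=(1-\tau)s$. Also $s\le4(1-\tau)s-\tau\kappa$, because $\tau\le1/2$ and $\tau\kappa\le s$. By H\"older's inequality,
\begin{align*}
\sum_\pi c'_\xi(\pi)2^{\phi(\pi)}&\le\sum_\pi\big(c_\xi(\pi)2^{\psi(\pi)}\big)^{1-\tau}\big(2^{-\kappa\#\pi}\big)^\tau\\
&\le\Big(\sum_\pi c_\xi(\pi)2^{\psi(\pi)}\Big)^{1-\tau}\Big(\sum_\pi2^{-\kappa\#\pi}\Big)^\tau~.
\end{align*}
There are at most $(h+1)^3\le2^{\kappa-1}$ different sweeps. So the lists of one node contribute a factor of at most $\sum_{i\ge0}2^{-i}=2$ to the last sum. By (\ref{eq:states}), that sum is at most $2^{2MN_j}$. Finally, $\tau\le s$.
\end{proof}

\subsection{Counting Endpoints of Walks}

A {\em pattern} is a sequence $P=(t_0,\ldots,t_r)$ of layers, with $r\ge0$ and $t_i\ne t_{i-1}$. The pair $(t_{i-1},t_i)$ is a {\em leg} of length $|t_i-t_{i-1}|$, and $|P|$ is the total length of the legs. Let $K_P(x,y)$ be the probability that there are states $x=y_0,y_1,\ldots,y_r=y$ and {\em distinct} sampled routes $\gamma_1,\ldots,\gamma_r$ such that $\gamma_i$ passes through both $(t_{i-1},y_{i-1})$ and $(t_i,y_i)$. For $r=0$ this is the identity matrix.

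The van den Berg--Kesten inequality \cite{BK85} states that, when the elements of a finite set are sampled independently, the probability that two increasing events are witnessed by disjoint sets of sampled elements is at most the product of their probabilities. Summing over the intermediate state, we get
\begin{equation}\label{eq:bk}
K_{P_1P_2}\le K_{P_1}K_{P_2}
\end{equation}
for a concatenation $P_1P_2$ of patterns. For a single leg $S=(t,t')$, a union bound gives
\begin{equation}\label{eq:leg}
K_S(x,y)\le\Delta\cdot\Pr_{z\in Z}\big[F_z^{t'-t}(x)=y\big]~.
\end{equation}

\begin{lemma}\label{lem:leg}
Let $0\le j<J$, and let $S$ be a leg of length $u\le T_j$. Then
\[
\Phi_j(K_S)\le\Psi_j(K_S)\le M\big(\lambda_0/2+5sN_j\lceil u/L^j\rceil\big)~.
\]
\end{lemma}
\begin{proof}
The first inequality holds since $\phi\le\psi$. In (\ref{eq:leg}), condition on the signs of $z$ at the levels smaller than $j$. Together with $x^{<j}$, they determine the final state of these levels and the word of each level-$j$ node. By Lemma \ref{lem:period}, each word has at most $\lceil u/L^j\rceil$ steps, and no bit of level at least $j$ is overwritten twice, whatever the remaining signs are. Revealing each remaining sign when it is used, we see that these words are performed under the fresh rule. Make every step a separate sweep. This gives a $j$-cover of total weight $\Delta$ by programs with $\|\pi\|=\#\pi\le MN_j\lceil u/L^j\rceil$.
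\end{proof}

\begin{lemma}\label{lem:induction}
Let $0\le j<J$. If every leg of $P$ has length at most $T_j$, then
\[
\Phi_j(K_P)\le M\big(\lambda_j|P|+12sN_j\big)~.
\]
\end{lemma}
\begin{proof}
We use induction on $j$. For $j=0$, Lemma \ref{lem:leg} and (\ref{eq:c1}) show that a leg $S$ of length $u$ has $\Phi_0(K_S)\le M\lambda_0u$. The claim then follows from (\ref{eq:bk}) and (\ref{eq:subadd}).

Suppose that the claim holds for some $j\le J-2$, and that all legs of $P$ have length at most $T_{j+1}$. Write $P=P_0S_1P_1\cdots S_rP_r$, where $S_1,\ldots,S_r$ are the legs longer than $T_j$. Some of the $P_i$ may have no legs. By the induction hypothesis, Lemma \ref{lem:descent} and the inequality $12N_j\le N_{j+1}$,
\[
\Psi_{j+1}(K_{P_i})\le M\big(\lambda_j|P_i|+10sN_{j+1}\big)~.
\]

Each long leg pays for the additive term of the piece that follows it. To check this, let $u=|S_i|>L^{j+1}/2$. Then $N_{j+1}\le N_{j+1}\lceil u/L^{j+1}\rceil\le2\theta^{j+1}u$ and $\lambda_0\le2^j\lambda_j\le\lambda_ju$. By Lemma \ref{lem:leg} and (\ref{eq:c1}),
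\[
\Psi_{j+1}(K_{S_i})+10sMN_{j+1}\le M\big(\lambda_0/2+30s\theta^{j+1}u\big)\le M\lambda_ju~.
\]
Now (\ref{eq:bk}) and (\ref{eq:subadd}) give $\Psi_{j+1}(K_P)\le M(\lambda_j|P|+10sN_{j+1})$. The entries of $K_P$ are probabilities, so Lemma \ref{lem:trunc} applies and yields the claim for $j+1$.
\end{proof}

\begin{lemma}\label{lem:ball}
Let $0\le j<J$ and let $\ell\ge1$ be an integer. The expected number of vertices of $\Gamma$ within distance $\ell$ of a given vertex is at most $3^\ell\cdot2^{M\lambda_j(\ell+L^j)}$.
\end{lemma}
\begin{proof}
Consider a vertex within distance $\ell$ of the given vertex $(t,x)$. Among the walks of length at most $\ell$ that reach it, choose one that is a concatenation of as few subpaths of sampled routes as possible. No route is used twice. Otherwise we could follow that route directly from its first use to its last, and the walk would not get longer because the graph is layered. So the expectation is at most $\sum_P\sum_yK_P(x,y)$, where $P$ ranges over the patterns that start at $t$ and have $|P|\le\ell$. There are at most $3^\ell$ such patterns.

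Split such a pattern at its legs that are longer than $T_j$. By Lemma \ref{lem:induction} and (\ref{eq:c1}), the matrix of a piece $P'$ without long legs has row sums at most $2^{M\lambda_j(|P'|+L^j)}$. By (\ref{eq:leg}), the matrix of a long leg has row sums at most $\Delta$. If this leg has length $u$, then $\lambda_0/2+\lambda_jL^j\le\lambda_j(2^j+L^j)\le\lambda_ju$. Hence, by (\ref{eq:bk}), the row sums of $K_P$ are at most $2^{M\lambda_j(|P|+L^j)}$.
\end{proof}

\section{Graphs without Short Detours}\label{sec:rigid}

Consider a graph $G$ with layers $0,\ldots,d$ that is the union of edge-disjoint {\em designated} paths, each visiting the layers $0,\ldots,d$ in this order. Let $G\setminus\gamma$ denote $G$ without the edges of $\gamma$. For an integer $R\ge1$, we call $G$ {\em $(R,d)$-rigid} if, for every designated path $\gamma$ and all distinct vertices $x,y$ on it,
\[
d_{G\setminus\gamma}(x,y)>R\cdot d_G(x,y)~.
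\]

\begin{lemma}\label{lem:rigid}
Suppose that (\ref{eq:c1}) holds, that $k>8bN_J/\lambda_0$, and that
\begin{equation}\label{eq:c2}
5R\lambda_j\le\theta^{j+1}e_{j+1}\qquad\mbox{for all }0\le j<J~.
\end{equation}
Then for infinitely many $n$ there is an $(R,d)$-rigid graph with $n$ vertices and at least $n^{1+2/k}$ designated paths.
\end{lemma}
\begin{proof}
Note that (\ref{eq:c2}) implies $\lambda_0\le e_1$, so $\Gamma$ is well defined. Call a route $\gamma$, sampled or not, {\em bad} if for some $t<t'$ its vertices in layers $t$ and $t'$ are within distance $R(t'-t)$ in the union of the sampled routes other than $\gamma$.

Choose $\gamma$ uniformly at random, independently of the sample. Fix $t<t'$, put $g=t'-t$, and choose $0\le j<J$ with $L^j\le g\le L^{j+1}$. If $\gamma$ is bad because of $t$ and $t'$, then $(t',x_{t'})$ lies in the ball of radius $Rg$ around $(t,x_t)$ in $\Gamma$. Apply Lemma \ref{lem:entropy} at level $j+1$ and Lemma \ref{lem:ball} at level $j$. They show that this has probability at most
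\[
o(1)+2^{-M\theta^{j+1}e_{j+1}g/2}\cdot3^{Rg}\cdot2^{2MR\lambda_jg}\stackrel{(\ref{eq:c2})}{\le}o(1)+3^{Rg}\cdot2^{-MR\lambda_jg/2}=o(1)~.
\]
The number of pairs $t,t'$ does not depend on $M$. So a random route is bad with probability $o(1)$.

For a fixed route, being bad is independent of being sampled. Thus the expected number of sampled routes that are not bad is $(1-o(1))\Delta|X|$. For large $M$, fix a sample with at least $\Delta|X|/2$ such routes, and let $G$ be their union. The case $t'=t+1$ shows that these routes are edge-disjoint, so $G$ is $(R,d)$-rigid.

The graph has $n=(d+1)|X|$ vertices and at least $\Delta n/(2d+2)$ designated paths. By (\ref{eq:states}), $\log n\le2bMN_J+\log(d+1)$, while $\log\Delta=M\lambda_0/2$. Since $\lambda_0/2>4bN_J/k$, we have $\Delta/(2d+2)\ge n^{2/k}$ for all large $M$.
\end{proof}

\begin{lemma}\label{lem:reduction}
Let $\alpha\ge1$ and $R\ge2\alpha$. Let $G$ be an $(R,d)$-rigid graph with $n$ vertices and at least $n^{1+2/k}$ designated paths, where $n^{1/(2k)}>Rd$.
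\begin{enumerate}
\item Every $(\alpha,\beta)$-spanner or emulator of $G$ with at most $n^{1+1.5/k}$ edges has $\beta>\alpha d$.
\item Every $(\alpha,\beta)$-hopset of $G$ with at most $n^{1+1.5/k}$ edges has $\beta\ge d/2$.
\item Suppose that every spanning subgraph $G'$ of $G$ can be encoded in $\lfloor n^{1+1.5/k}\rfloor$ bits, from which one can recover for all $x,y$ an estimate between $d_{G'}(x,y)$ and $\alpha d_{G'}(x,y)+\beta$. Then $\beta>\alpha d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H$ be the spanner, emulator or hopset. For every edge of $H$ of weight at most $Rd$, fix a shortest path in $G$ between its endpoints. This path is no longer than the edge. Together these paths have fewer than $n^{1+2/k}$ edges, so they avoid all the edges of some designated path $\gamma$. Let $x,y$ be the endpoints of $\gamma$.

For the first item, a path in $H$ from $x$ to $y$ of length at most $Rd$ would expand to a walk in $G\setminus\gamma$ of length at most $Rd$. No such walk exists, so $\alpha d+\beta>Rd\ge2\alpha d$.

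For the second item, take a path in $G\cup H$ from $x$ to $y$ with at most $\beta$ edges and length at most $\alpha d$. It expands to a walk in $G$ that uses edges of $\gamma$ at most $\beta$ times. Removing these steps leaves walks in $G\setminus\gamma$ between vertices of $\gamma$, which together advance at least $d-\beta$ layers. By rigidity, $\alpha d\ge R(d-\beta)$, and so $\beta\ge d/2$.

For the third item, two different sets of designated paths must give subgraphs with the same encoding. Take a designated path that belongs to exactly one of the two sets. The estimate for its endpoints is at most $\alpha d+\beta$, and it is also greater than $Rd$.
\end{proof}

\section{Lower Bounds for Spanners, Emulators and Hopsets}\label{sec:lower}

It remains to choose the parameters. In type I we can keep $L$ constant, which gives $\Theta(\log k)$ levels and the tight bound on $\alpha$.

\begin{theorem}\label{thm:main}
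There is a constant $c>0$ such that the following holds for every sufficiently large $k$ and every $1\le\alpha\le\log k$. For infinitely many $n$ there is an unweighted $n$-vertex graph for which every $(\alpha,\beta)$-spanner or emulator with at most $n^{1+1.5/k}$ edges has
\[
\beta\ge c\,k\sqrt{(\log k)/\alpha}~,
\]
and every $(\alpha,\beta)$-hopset with at most $n^{1+1.5/k}$ edges has $\alpha\beta\ge c\,k\sqrt{(\log k)/\alpha}$.
\end{theorem}
\begin{proof}
Let $R=\lceil2\alpha\rceil$. Use type I with $h=1023$ and $b=9300R$. Then $L=4092$, $\theta=1$, $s=\kappa=31$ and $\eps=310/1023<1/2$. For a given $J\ge2$, choose $\lambda_0$ so that $\lambda_{J-1}=60s=1860$. The $\lambda_j$ decrease with $j$, so (\ref{eq:c1}) holds.

By (\ref{eq:tau}), $1-\tau_i\ge1-1/e_i=e_{i+1}/e_i$. Therefore
\[
\lambda_j=1860\prod_{i=j+1}^{J-1}(1-\tau_i)^{-1}\le1860\cdot\frac{e_{j+1}}b=\frac{e_{j+1}}{5R}~,
\]
which is (\ref{eq:c2}). In the other direction,
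\[
\frac{\lambda_0}{1860}\ge\exp\Big(\sum_{i=1}^{J-1}\tau_i\Big)\ge\exp\Big(\frac12\sum_{i=1}^{J-1}\frac1{b+31+i}\Big)\ge\sqrt{\frac{b+31+J}{b+32}}=\Omega\big(\sqrt{J/R}\big)~.
\]

Let $k_J=8bL^J/\lambda_0$. As a function of $J$, the value $\lambda_0$ is increasing and grows at most linearly. So $k_{J+1}\le Lk_J$ and $k_J\to\infty$. Also $k_2=O(\log k)<k$. Choose the largest $J$ with $k_J<k$. Then
\[
k\le Lk_J=O(Rd/\lambda_0)~.
\]
Since $\lambda_0\ge1$ and $R=O(\log k)$, this implies $J=\Omega(\log k)$. Using it once more,
\[
\alpha d=\Omega(k\lambda_0)=\Omega\big(k\sqrt{(\log k)/\alpha}\big)~.
\]
Lemmas \ref{lem:rigid} and \ref{lem:reduction} complete the proof.
\end{proof}

In particular, if every graph has an $(\alpha,Ck)$-spanner of size $O_k(n^{1+1/k})$, then $\alpha\ge\min\{1,(c/C)^2\}\cdot\log k$. This matches the $(O(\log k),O(k))$-spanners of \cite{CL26}.

Type II has fewer levels, but in it the rates $\lambda_j$ decay geometrically. This gives a stronger bound when $\alpha$ is small.

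\begin{theorem}\label{thm:const}
There is a constant $c>0$ such that the following holds for every sufficiently large $k$ and every $1\le\alpha\le c\log k/(\log\log k)^3$. For infinitely many $n$ there is an unweighted $n$-vertex graph for which every $(\alpha,\beta)$-spanner, emulator or hopset with at most $n^{1+1.5/k}$ edges has
\[
\beta\ge k^{1+c/(\alpha(\log\log k)^2)}~.
\]
\end{theorem}
\begin{proof}
Let $R=\lceil2\alpha\rceil$. Use type II with $h=\lceil\log k\rceil^3$, $m=1800R\kappa$ and $\lambda_0=60s=1/(30R)$. Then $\kappa=\Theta(\log\log k)$, and $\eps=18000R\kappa^2/h\le1/2$ for large $k$. Let $J$ be the largest integer for which $8N_J/\lambda_0=240R(4hm)^J$ is smaller than $k$. Then $J=\Theta(\log k/\log\log k)$.

By (\ref{eq:tau}), $\theta\le1-\tau_j\le\theta(1+\eps/m)$. The left inequality gives (\ref{eq:c1}). Since $J\eps/m=10\kappa J/h\le1$, the right inequality gives
\[
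5R\lambda_j\le15R\lambda_0\theta^j=\theta^j/2\le\theta^{j+1}~,
\]
which is (\ref{eq:c2}). Finally, by the maximality of $J$,
\[
d=\Big(1+\frac1m\Big)^JN_J\ge2^{J/m}\cdot\frac k{960Rhm}\ge\frac{k^{1+\Omega(1/(\alpha(\log\log k)^2))}}{(\log k)^{O(1)}}~,
\]
with absolute constants. If $c$ is small enough, then the bound on $\alpha$ lets us absorb the denominator, and a further factor of 2, into the exponent. Now apply Lemmas \ref{lem:rigid} and \ref{lem:reduction}.
\end{proof}

\begin{remark}
By the third item of Lemma \ref{lem:reduction}, the spanner bounds of both theorems also hold for distance oracles of $n^{1+1.5/k}$ bits, regardless of the query time.
\end{remark}

\section{An Upper Bound}\label{sec:upper}

Here we combine the hierarchy of \cite{CL26} with the jumps of \cite{EGN19}. The analysis in \cite{CL26} halves the path at every level. With jumps the ratio between consecutive scales can be any real number. Edge weights are handled as in the hopset of \cite{EGN19}, by placing one edge of the graph between consecutive segments.

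\begin{theorem}\label{thm:upper}
Let $28\le\alpha\le\log k$. Every unweighted $n$-vertex graph has an $(\alpha,\alpha k^{1+O(1/\alpha)})$-spanner with $O_k(n^{1+1/k})$ edges. Every $n$-vertex graph with positive weights and aspect ratio $\Lambda$ has an $(\alpha,k^{1+O(1/\alpha)})$-hopset with $O((n^{1+1/k}+n\log k)\log(2\Lambda))$ edges.
\end{theorem}
\begin{proof}
We may assume that $G$ is connected. Put $a=\alpha/7\ge4$, $\rho=1/2-1/a$ and $I=\lceil\log k\rceil$, so that $\rho^{-I}=k^{1+O(1/\alpha)}$. Given a scale $\ell_0$, let $\ell_i=\rho^i\ell_0$ and $r_i=a\ell_i$. Note that $r_i=2r_{i+1}+2\ell_i$.

Let $V_0=V$. For $0\le i<I$, form $A_i$ by sampling each vertex of $V_i$ with probability $q_i=n^{-1/2^{i+1}}$, and let
\[
V_{i+1}=\{v\in V_i:d_G(v,A_i)>r_{i+1}\}~.
\]
Let $A_I=V_I$ and $V_{I+1}=\emptyset$. If $A_i\ne\emptyset$, let the pivot $p_i(v)$ be the vertex of $A_i$ nearest to $v$, with ties broken consistently. The set $H$ joins every vertex to all its pivots. For each $i$, it also joins every two vertices of $A_i$ that are at distance at most $r_i$.

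{\em Size.} Let $i\ge1$. A vertex of $V_{i-1}$ that has $g$ vertices of $V_{i-1}$ within distance $r_i$ remains in $V_i$ with probability $(1-q_{i-1})^g$. Since $g(1-q)^g\le1/q$, the expected number of pairs in $V_i$ at distance at most $r_i$ is at most $n^{1+1/2^i}$. This also holds for $i=0$. So in expectation at most $q_i^2n^{1+1/2^i}=n$ pairs are joined inside $A_i$ for $i<I$, and at most $n^{1+1/k}$ inside $A_I$. Fix an outcome with $|H|=O(n^{1+1/k}+n\log k)$.

{\em Jumps.} Let $v$ be a vertex on a shortest path from $x$ to $y$. Let $P_i$ be the longest subpath that starts at $v$, leads towards $y$, and has length at most $\ell_i$. Choose the smallest $i$ such that $P_i$ is not contained in $V_{i+1}$. By minimality, $P_i$ is contained in $V_i$. So some vertex of $P_i$ is within distance $r_{i+1}$ of $A_i$. If $v'$ is the last vertex of $P_i$, it follows that
\[
d_G(v,p_i(v))+d_G(v',p_i(v'))\le2r_{i+1}+\ell_i~,
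\]
and hence $d_G(p_i(v),p_i(v'))\le r_i$. Thus $H$ has a path from $v$ to $v'$ with at most three edges and length at most $2r_i=2a\ell_i$. We call this path the jump from $v$.

{\em Spanners.} Choose $\ell_0$ so that $\ell_I=1$, and replace every edge of $H$ by a shortest path. The paths to the pivots of one level can be chosen to form a forest, and every other path has at most $r_0=O_k(1)$ edges. This gives the size bound. Starting from $x$, jump until $y$ is reached. Every jump except the last advances by $\lfloor\ell_i\rfloor\ge\ell_i/2$, so its stretch is at most $4a\le\alpha$. The last jump has length at most $2a\ell_0=2a\rho^{-I}$.

{\em Hopsets.} Take the union of the sets $H$ over the $O(\log(2\Lambda))$ relevant powers of two $\ell_0$. For a pair $x,y$, use the scale with $\ell_0/2<d_G(x,y)\le\ell_0$. After every jump that does not end at $y$, take the next edge of the shortest path. This jump and this edge together advance by more than $\ell_i\ge\ell_I$, use at most four hops, and have stretch at most $2a+1$. A jump that ends at $y$ has length at most $2a\ell_0\le4a\cdot d_G(x,y)$. So the stretch is at most $6a+1\le\alpha$, and the number of hops is at most $4(\rho^{-I}+1)$.
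\end{proof}

For $\alpha\le\log k/\log\log k$ we have $\alpha\le k^{1/\alpha}$, so Theorem \ref{thm:upper} gives the upper bound in (\ref{eq:both}).

\end{document}
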